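\documentclass[12pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{section}

\begin{document}

\title[Approximation constants and renorming]{Approximation constants that no renorming can improve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bounded approximation property, Metric approximation property, $\pi$-property, Finite-dimensional decomposition, Monotone basis, Universal Banach space}
\subjclass[2020]{Primary 46B28, 46B03; Secondary 46B04, 46B10, 46B15}

\begin{abstract}
For every $\lambda>1$, we construct a Banach space with separable bidual whose identity is a pointwise limit of finite-rank projections of norm at most $\lambda$, and which fails the $\mu$-bounded approximation property in every equivalent norm whenever $\mu<\lambda$. Thus a separable space with the bounded approximation property need not have the commuting bounded approximation property or a renorming with the metric approximation property, and a separable space with the $\pi$-property need not have a finite-dimensional decomposition. It follows also that a complemented subspace of a space with a basis need not be isomorphic to a $1$-complemented subspace of a space with a monotone basis.
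\end{abstract}
\maketitle

\section{Introduction and main results}

Let $X$ be a separable Banach space. An \emph{approximating sequence} on $X$ is a sequence of finite-rank operators $T_n:X\to X$ converging pointwise to the identity. The space has the \emph{bounded approximation property} (BAP) if such a sequence exists. It has the \emph{$\lambda$-BAP} if one can take $\Vert T_n\Vert\le\lambda$, and the \emph{metric approximation property} (MAP) if it has the $1$-BAP. If the operators can be chosen to commute, then $X$ has the \emph{commuting BAP}. If they can be chosen to be projections (of norm at most $\lambda$), then $X$ has the \emph{$\pi$-property} (the \emph{$\pi_\lambda$-property}). An approximating sequence with $T_mT_n=T_{\min\{m,n\}}$ for all $m,n$ amounts to a \emph{finite-dimensional decomposition} (FDD).

Our starting point is the isometric theory of universal spaces, in which monotone bases take the place of bases. O.~Kurka \cite{kurka} found an isometric embedding of separable spaces into spaces with a monotone basis which preserves isometric non-universality. He deduced that analytic families of non-universal spaces fit isometrically into non-universal spaces with a monotone basis. For spaces which already have a monotone basis, the copies can be made $1$-complemented, and a version of Pe\l czy\'nski's universal space contains $1$-complemented isometric copies of all of them \cite{kurka1}. Since every basis is monotone in a suitable norm, nothing is lost here in comparison with the isomorphic theory.

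The isomorphic theory of complemented universality reaches further, however. By \cite{jrz,kadec,pelczynski}, one space with a basis contains complemented copies of all separable spaces with the BAP. On the other hand, a $1$-complemented subspace of a space with a monotone basis has the MAP. So an attempt to cover the same spaces by the isometric theory leads to the first of the following three questions on separable Banach spaces.

\begin{itemize}
\item[(Q1)] Does every space with the BAP have an equivalent norm with the MAP?
\item[(Q2)] Does the BAP imply the commuting BAP?
\item[(Q3)] Does every space with the $\pi$-property have an FDD?
\end{itemize}

These questions originate in the work of W.~B.~Johnson, H.~P.~Rosenthal and M.~Zippin in the early seventies \cite{johnson1,johnson2,jrz}; see \cite{caskal} and the survey \cite{casazza}. The first two are equivalent: the commuting BAP yields a renorming with the MAP \cite{johnson2}, and P.~G.~Casazza and N.~J.~Kalton \cite{caskal} proved that the MAP implies the commuting BAP. Concerning the third one, Johnson \cite{johnson1} proved that the $\pi_1$-property implies the existence of an FDD. All three answers are positive for reflexive spaces and, more generally, for spaces whose dual has the BAP (see \cite{casazza}).

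After P.~Enflo's space without the approximation property \cite{enflo}, other properties of this kind were separated by T.~Figiel and W.~B.~Johnson \cite{figjoh}, by S.~J.~Szarek \cite{szarek} and by C.~J.~Read (see \cite{casazza}). A recent preprint \cite{ma} separates the approximation property from the BAP in a dual space. To our knowledge, (Q1)--(Q3) have remained open. We answer them in the negative, and we show that renorming may be unable to decrease the approximation constant at all.

\begin{theorem}\label{thmmain}
For every $\lambda>1$, there exists a Banach space $X$ such that $X^{**}$ is separable, $X^{**}/X$ is reflexive, and

{\rm (a)} $X$ has the $\pi_\lambda$-property, and so the $\lambda$-BAP,

{\rm (b)} for $1\le\mu<\lambda$, no space isomorphic to $X$ has the $\mu$-BAP,

{\rm (c)} $X$ does not have the commuting BAP.
\end{theorem}

In particular, the constant $1$ in the theorems of Johnson and of Casazza and Kalton cannot be replaced by any larger number.

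\begin{corollary}\label{cor1}
For every $\varepsilon>0$, there exists a separable Banach space with the $\pi_{1+\varepsilon}$-property which has no FDD, fails the commuting BAP, and fails the MAP in every equivalent norm.
\end{corollary}

For universal spaces, we obtain the following consequence. Notice that no bound is imposed on the isomorphisms.

\begin{corollary}\label{cor2}
{\rm (1)} There is a complemented subspace of a space with a basis which is not isomorphic to a $1$-complemented subspace of any space with a monotone basis.

{\rm (2)} For every separable space $U$ with the BAP and every $C\ge1$, there is a separable space with the BAP which is not isomorphic to any $C$-complemented subspace of $U$.
\end{corollary}

Let us describe the idea. The second adjoints of an approximating sequence have a limit $R$ on $X^{**}$, and the spectral radius of $R$ does not depend on the choice of an equivalent norm. We force $R$ to behave like an analytic function on the disc of radius $\lambda$. The value at $1$ is $1$, because $R$ fixes $X$. The value at $0$ is $0$, because $R$ is a limit of finite-rank operators and the part of $X^{**}$ placed at $0$ fails the approximation property. By the Schwarz lemma, the supremum of the modulus of such a function is at least $\lambda$. Lemma~\ref{lemma1} makes this precise in an auxiliary reflexive space. There, different points of the disc carry $\ell_p$-sums with different exponents, which no operator can mix substantially, and these sums are tied together by Mazur maps. Lemma~\ref{lemma2} places the auxiliary space in the bidual of a space with the $\pi_\lambda$-property.

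Several ingredients come from earlier work. Limits of approximating sequences in the bidual were studied by G.~Godefroy and N.~J.~Kalton \cite{godkal}. The fact that $\ell_p$ and $\ell_q$ can be placed close to each other when $p$ is close to $q$ goes back to M.~I.~Kadets (see \cite{kalost}). The space $Z$ of Section~\ref{sec:second} is a form of the James--Lindenstrauss construction \cite{james,lindenstrauss} due to S.~F.~Bellenot \cite{bellenot}. Spaces of this type were used for approximation problems in \cite{figjoh,lindenstrauss}, and in combination with pull-backs in \cite{cabcas}. Apart from textbook facts, the only result we use without proof is Theorem~\ref{davie}.

\section{Preliminaries}

We work with real Banach spaces, and all operators are bounded and linear. The distance of an operator $S$ from the compact operators is denoted by $\Vert S\Vert_e$. If $S$ acts on a direct sum and $E$ is one of the summands, then the \emph{compression} of $S$ to $E$ is the restriction $S|_E$ followed by the coordinate projection onto $E$.

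We call an operator \emph{boundedly approximable} if it belongs to the closure, in the weak operator topology, of a bounded set of finite-rank operators. This property is preserved by composition with operators on either side. A convex set of operators has the same closure in the weak and in the strong operator topology. Hence a separable space has the BAP if and only if its identity is boundedly approximable.

For a proof of the next theorem, see \cite{davie} and \cite[Theorem~2.d.6]{lintza}.

\begin{theorem}[Davie, Figiel]\label{davie}
For $2<p<\infty$, the space $\ell_p$ has a closed subspace which fails the approximation property, and so the BAP.
\end{theorem}

For an operator $S$ on a Banach space $E$, we put
$$ \beta(S)=\sup\Big\{\limsup_{n\to\infty}\Vert Sx_n\Vert : x_n\in B_E,\ x_n\to0\text{ weakly}\Big\}. $$
Clearly, $\beta(SS')\le\beta(S)\beta(S')$, and $\beta(S)$ does not change when a compact operator is added to $S$.

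For $1<p<\infty$, let $\mathcal K_p$ be the class of Banach spaces isometric to a subspace of an $\ell_p$-sum of a sequence of finite-dimensional spaces. These spaces are reflexive. Let $(x_n)$ be a weakly null sequence in a space from $\mathcal K_p$ with $\Vert x_n\Vert\to a$. By the gliding hump argument, after passing to a subsequence, there are disjointly supported vectors $y_n$ of norm $a$ in the $\ell_p$-sum with $\sum\Vert x_n-y_n\Vert\le1$. This subsequence and all its further subsequences satisfy
\begin{equation}\label{hump}
\Big|\,\Vert x_1+\dots+x_m\Vert-am^{1/p}\Big|\le1,\quad m\in\mathbb N.
\end{equation}

We say that a Banach space has \emph{property $(L_q)$} if every weakly null sequence with $\Vert x_n\Vert\to a$ has a subsequence satisfying $\Vert x_1+\dots+x_m\Vert\ge am^{1/q}-1$ for all $m$. So, the members of $\mathcal K_q$ have $(L_q)$. We need the following form of Pitt's theorem.

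\begin{lemma}\label{pitt}
If $1<q<p<\infty$, then every operator $S$ from a space in $\mathcal K_p$ into a space with $(L_q)$ is compact.
\end{lemma}

\begin{proof}
Otherwise, there is a normalized weakly null sequence $(x_n)$ with $\Vert Sx_n\Vert\to a>0$. Passing to a subsequence twice, we get $am^{1/q}-1\le\Vert S\Vert(m^{1/p}+1)$ for all $m$, which is impossible.
\end{proof}

\section{First lemma}

\begin{lemma}\label{lemma1}
Let $\lambda>1$. Then there exist a separable reflexive space $W$, a closed subspace $M\subset W$, an operator $\Phi$ on $W$, projections $P_1,P_2,\dots$ on $W$ and finite-dimensional subspaces $D_1\subset D_2\subset\dots$ with dense union in $W$ such that

{\rm (i)} $\Vert\Phi\Vert\le\lambda$ and $\Phi w=w$ for $w\in M$,

{\rm (ii)} $\Vert P_n\Vert\le1$, $P_mP_n=P_{\min\{m,n\}}$ and $P_n\Phi=\Phi P_n$,

{\rm (iii)} $\Phi P_nW\subset D_n\subset P_nW$,

{\rm (iv)} every operator from $W$ into a space with $(L_2)$ is compact,

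{\rm (v)} if $A$ is a boundedly approximable operator on $W$ with $Aw=w$ for $w\in M$, and if $1\le\mu<\lambda$, then $\sup_m\mu^{-m}\Vert A^m\Vert_e=\infty$.
\end{lemma}

The space $W$ will be a sum of spaces $W_k$, $k\ge2$. We fix $k$ for now, and we omit it from the notation up to the end of Claim~\ref{claim13}. Put $\delta=k^{-2k}$ and
$$ t_0=0,\qquad t_j=1-(j-1)\delta,\quad 1\le j\le k. $$
These are distinct points of $[0,1]$, and $t_1=1$. With the convention $0^0=1$, the formula
$$ N(c)=\sup_{m\ge0}\lambda^{-m}\Big|\sum_{j=0}^kc_jt_j^m\Big|,\quad c=(c_0,\dots,c_k)\in\mathbb R^{k+1}, $$
defines a norm, since the Vandermonde matrix is invertible. Let $e_0,\dots,e_k$ be the unit vectors of $\mathbb R^{k+1}$, and let $\gamma=\max_{m\in\mathbb N}m\lambda^{-m}$.

\begin{claim}\label{claim11}
{\rm (1)} $N(e_j)=1$ for all $j$, and $N(e_j-e_1)\le\gamma k\delta$ for $j\ge1$.

{\rm (2)} $N\big((t_jc_j)_{j=0}^k\big)\le\lambda N(c)$ for all $c$.

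{\rm (3)} There is $c$ such that $c_0=1$, $|c_j|\le\delta^{1-k}$ for $j\ge1$, and $N(c)\le\lambda^{-k}$.
\end{claim}

\begin{proof}
Assertions (1) and (2) follow from the definition and from the inequality $1-t_j^m\le m(1-t_j)$. For (3), consider the Blaschke product
$$ b(\zeta)=\prod_{j=1}^k\frac{\lambda(\zeta-t_j)}{\lambda^2-t_j\zeta}. $$
It is holomorphic in a neighborhood of the disc $|\zeta|\le\lambda$, it has modulus $1$ on the boundary circle, and its zeros $t_1,\dots,t_k$ are simple. Put $c_0=1$ and $c_j=b(0)/(t_jb'(t_j))$ for $j\ge1$. By the residue theorem,
$$ \sum_{j=0}^kc_jt_j^m=\frac1{2\pi i}\int_{|\zeta|=\lambda}\frac{b(0)\zeta^m}{\zeta\, b(\zeta)}\,d\zeta,\quad m\ge0. $$
Therefore $N(c)\le|b(0)|=\lambda^{-k}t_1\cdots t_k\le\lambda^{-k}$. Moreover, $|b(0)|/t_j\le\lambda^{-k}$ and
$$ |b'(t_j)|=\frac{\lambda}{\lambda^2-t_j^2}\prod_{1\le l\le k,\ l\ne j}\frac{\lambda|t_j-t_l|}{\lambda^2-t_lt_j}\ge\lambda^{-k}\delta^{k-1}, $$
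which gives $|c_j|\le\delta^{1-k}$.
\end{proof}

Put $p_0=4-\frac1k$. We choose exponents $p_0<p_1<\dots<p_k<4-\frac1{k+1}$ such that
\begin{equation}\label{close}
\Big|\sum_{j=0}^kc_j\,a^{1/p_j}b^{1-1/p_j}\Big|\le a+b\quad\text{whenever } a,b\ge0\text{ and }N(c)\le1.
\end{equation}
To see that this is possible, note that by homogeneity only the compact set given by $a+b=1$ and $N(c)\le1$ has to be considered. If all $p_j$ were equal to $p_0$, then the left-hand side would be at most $a/p_0+(1-1/p_0)b\le3/4$ on this set, as $|\sum c_j|\le N(c)$. By uniform continuity, \eqref{close} holds once all $p_j$ are close enough to $p_0$.

Using Theorem~\ref{davie}, we choose a closed subspace $Y\subset\ell_{p_0}$ without the BAP. Let $F_1\subset F_2\subset\dots$ be non-zero finite-dimensional subspaces of $Y$ with dense union, and let
$$ E_0=\ell_{p_0}(Y),\qquad E_j=\Big(\sum_{n=1}^\infty F_n\Big)_{\ell_{p_j}}\ \ (1\le j\le k),\qquad G=\Big(\sum_{n=1}^\infty F_n\Big)_{\ell_1}. $$
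The norm of $E_j$ is denoted by $\Vert\cdot\Vert_j$. We have $E_j\in\mathcal K_{p_j}$ for all $j$, including $j=0$. The Mazur maps $\omega_j:G\to E_j$ are defined by
$$ \omega_j(g)(n)=\Vert g(n)\Vert^{1/p_j-1}g(n), $$
where zero coordinates are mapped to zero. Then $\Vert\omega_j(g)\Vert_j^{p_j}=\Vert g\Vert$, and $\omega_j(B_G)=B_{E_j}$ for $j\ge1$.

We define $W_k$ as the space $E_0\oplus\dots\oplus E_k$ with the norm $\Vert\cdot\Vert$ whose unit ball is
\begin{equation}\label{ball}
\overline{\mathrm{co}}\,\bigg(B_{E_0}\cup\Big\{\sum_{j=0}^kc_j\,\omega_j(g):N(c)\le1,\ g\in B_G\Big\}\bigg).
\end{equation}
This set is bounded and symmetric, and it contains every $B_{E_j}$ because $N(e_j)=1$. Hence $\Vert\cdot\Vert$ is equivalent to the usual norms on the direct sum. The constant of equivalence depends on $k$, but on each single summand it does not.

\begin{claim}\label{claim12}
We have $\frac12\Vert x\Vert_i\le\Vert x\Vert\le\Vert x\Vert_i$ for $0\le i\le k$ and $x\in E_i$.
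\end{claim}

\begin{proof}
Only the first inequality needs a proof. Let $\Vert x\Vert_i=1$ and $b_n=\Vert x(n)\Vert^{p_i}$, so that $\sum b_n=1$. Choose $y_n^*\in B_{Y^*}$ with $y_n^*(x(n))=\Vert x(n)\Vert$ and put
$$ f(x_0,\dots,x_k)=\sum_{j=0}^k\sum_{n=1}^\infty b_n^{1-1/p_j}\,y_n^*(x_j(n)). $$
By H\"older's inequality, $f$ is a continuous functional on $W_k$ and $|f|\le1$ on $B_{E_0}$. If $N(c)\le1$, $g\in B_G$ and $a_n=\Vert g(n)\Vert$, then \eqref{close} gives
$$ \Big|f\Big(\sum_jc_j\omega_j(g)\Big)\Big|\le\sum_n\Big|\sum_jc_j\,a_n^{1/p_j}b_n^{1-1/p_j}\Big|\le\sum_n(a_n+b_n)\le2. $$
So $\Vert f\Vert\le2$, while $f(x)=1$.
\end{proof}

The next claim says that the diagonal of an arbitrary operator obeys the relations built into \eqref{ball}. For operators on $E_j$, the quantity $\beta$ is always computed in the norm $\Vert\cdot\Vert_j$.

\begin{claim}\label{claim13}
Let $B$ be an operator on $W_k$, and let $B_j$ be its compression to $E_j$. Let $g_1,g_2,\dots\in G$ be norm-one vectors with finite and pairwise disjoint supports. Then, for $c\in\mathbb R^{k+1}$ and $0\le i\le k$,
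$$ \frac12|c_i|\limsup_{n\to\infty}\Vert B_i\,\omega_i(g_n)\Vert_i\le N(c)\Vert B\Vert_e+\sum_{j\ne i}|c_j|\,\beta(B_j). $$
If $i\ge1$, then the same holds with $\beta(B_i)$ in place of the upper limit.
\end{claim}

\begin{proof}
For each $j$, the sequence $(\omega_j(g_n))_n$ is normalized and weakly null in $E_j$. So none of the terms changes under a compact perturbation of $B$, and it is enough to prove the inequality with $\Vert B\Vert$ in place of $\Vert B\Vert_e$.

Let $B_{lj}:E_j\to E_l$ be the matrix entries of $B$, so that $B_{jj}=B_j$. We pass to a subsequence along which all limits
$$ a_{lj}=\lim_{n\to\infty}\Vert B_{lj}\,\omega_j(g_n)\Vert_l $$
exist, $a_{ii}$ equals the upper limit in question, and each sequence $(B_{lj}\,\omega_j(g_n))_n$ satisfies \eqref{hump} with $a=a_{lj}$ and $p=p_l$. The averages $u_m=\frac1m(g_1+\dots+g_m)$ have norm one in $G$, and
$$ \omega_j(u_m)=m^{-1/p_j}\sum_{n=1}^m\omega_j(g_n). $$
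Consequently,
$$ \Vert B_{lj}\,\omega_j(u_m)\Vert_l=a_{lj}\,m^{1/p_l-1/p_j}+o(1),\quad m\to\infty. $$
If $l>j$, this tends to $0$ because $p_l>p_j$. If $l<j$, it tends to $0$ because $a_{lj}=0$ by Lemma~\ref{pitt}. If $l=j$, it tends to $a_{jj}\le\beta(B_j)$.

By \eqref{ball}, the vector $\sum_jc_j\omega_j(u_m)$ has norm at most $N(c)$. Applying $B$ to it, we get
$$ \Big\Vert\sum_{j=0}^kc_jB_j\,\omega_j(u_m)\Big\Vert\le N(c)\Vert B\Vert+o(1). $$
The triangle inequality and Claim~\ref{claim12} now give
$$ \frac12|c_i|a_{ii}\le N(c)\Vert B\Vert+\sum_{j\ne i}|c_j|a_{jj}, $$
which proves the first assertion.

Let $i\ge1$. Since the spaces $F_n$ are finite-dimensional, every weakly null sequence in $B_{E_i}$ has a subsequence which differs by a norm-null sequence from $(a\,\omega_i(g_n))_n$, for some $0\le a\le1$ and some $(g_n)$ as in the statement. The second assertion follows.
\end{proof}

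From now on, $k$ varies, and we write $\delta_k$, $t_{k,j}$, $p_{k,j}$, $Y_k$, $F_{k,n}$ and $E_{k,j}$. Put
$$ W=\Big(\sum_{k=2}^\infty W_k\Big)_{\ell_4}. $$
This space is separable and reflexive. The other objects are defined as follows:
\begin{itemize}
\item $M$ is the closed linear span of the spaces $E_{k,1}$, $k\ge2$,
\item $\Phi$ acts on $E_{k,j}$ as multiplication by $t_{k,j}$,
\item $P_n$ vanishes on $W_k$ for $k>n$, and for $k\le n$ it keeps the first $n$ coordinates in each $E_{k,j}$ and replaces the others with zero,
\item $D_n$ consists of those $w\in P_nW$ whose component in $E_{k,0}=\ell_{p_{k,0}}(Y_k)$ has all coordinates in $F_{k,n}$, for each $k\le n$.
\end{itemize}
By \eqref{ball} and Claim~\ref{claim11}(2), we have $\Vert\Phi\Vert\le\lambda$. As $t_{k,1}=1$, we get (i). Truncations commute with the Mazur maps, so they preserve the set \eqref{ball}, and (ii) follows. The spaces $D_n$ are finite-dimensional and increasing, and their union is dense. Since $\Phi$ vanishes on every $E_{k,0}$, we get (iii).

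For an operator $B$ on $W$, let $B_{k,j}$ denote its compression to $E_{k,j}$.

\begin{claim}\label{claim14}
{\rm (1)} If $1<q<p_{k,0}$, then every operator from the space $W_{\ge k}=(\sum_{l\ge k}W_l)_{\ell_4}$ into a space with $(L_q)$ is compact. In particular, {\rm (iv)} holds.

{\rm (2)} If $B,B'$ are operators on $W$, then $(BB')_{k,j}-B_{k,j}B'_{k,j}$ is compact.
\end{claim}

\begin{proof}
(1) Let $S$ be such an operator. By Lemma~\ref{pitt}, it is compact on each $W_l$, $l\ge k$. So it suffices to show that $\Vert S|_{W_{\ge l}}\Vert\to0$. If this fails, then there are norm-one vectors $x_n$, supported by disjoint finite sets of summands, with $\inf\Vert Sx_n\Vert>0$. They are isometrically equivalent to the unit vectors of $\ell_4$, which contradicts Lemma~\ref{pitt}.

(2) Write $W=U_-\oplus E_{k,j}\oplus U_+$, where $U_-$ is the sum of the finitely many spaces $E_{l,i}$ with $p_{l,i}<p_{k,j}$, and $U_+$ is the sum of $W_{\ge k+1}$ and of the spaces $E_{k,i}$ with $i>j$. The difference in question is the sum of an operator on $E_{k,j}$ which factors through $U_-$ and an operator which factors through $U_+$. By Lemma~\ref{pitt} and (1), all operators $E_{k,j}\to U_-$ and $U_+\to E_{k,j}$ are compact.
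\end{proof}

\begin{claim}\label{claim15}
Let $1\le\mu<\lambda$, and let $A$ be an operator on $W$ with $\sup_m\mu^{-m}\Vert A^m\Vert_e<\infty$. Then there are a real polynomial $h$ with $h(0)=1$ and $h(1)=0$, and positive numbers $K$ and $\tau<\lambda$, such that
$$ \Vert h(A)^k\Vert_e\le K\tau^k,\quad k\in\mathbb N. $$
\end{claim}

\begin{proof}
Choose $\nu$ with $\mu<\nu<\lambda$. On the circle $|\zeta|=\nu$, the polynomials $(1-\zeta)\sum_{m=0}^n(\zeta/\nu^2)^m$ converge uniformly to the function $(1-\zeta)/(1-\zeta/\nu^2)$, whose modulus there equals $\nu$. Let $h$ be one of these polynomials for which $\tau=\max_{|\zeta|=\nu}|h(\zeta)|$ is less than $\lambda$. By the Cauchy estimates, the coefficient of $\zeta^m$ in $h^k$ has modulus at most $\tau^k\nu^{-m}$. Thus, if $\Vert A^m\Vert_e\le C\mu^m$ for all $m\ge0$, we can take $K=C\sum_{m\ge0}(\mu/\nu)^m$.
\end{proof}

\begin{claim}\label{claim16}
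Property {\rm (v)} holds.
\end{claim}

\begin{proof}
Assume that $A$ and $\mu$ violate (v). Let $h$, $K$ and $\tau$ be given by Claim~\ref{claim15}, and put $H=h(A)$. Since $h(1)=0$, the operator $H$ vanishes on $M$. Since $h(0)=1$, each operator $I-H^k$ is a product of $A$ and a polynomial in $A$, and so it is boundedly approximable.

Let $k\ge2$. We apply Claim~\ref{claim13} twice, each time to the compression to $W_k$ of an operator on $W$. Such a compression does not increase $\Vert\cdot\Vert_e$.

First, we use the operator $H$, the vector $c=e_j-e_1$ and the index $i=j$, where $2\le j\le k$. As $H_{k,1}=0$, Claim~\ref{claim11}(1) gives
$$ \beta(H_{k,j})\le Lk\delta_k,\quad 1\le j\le k, $$
where $L=2\gamma\Vert H\Vert$ does not depend on $k$. By Claim~\ref{claim14}(2),
$$ \beta\big((H^k)_{k,j}\big)\le(Lk\delta_k)^k,\quad 1\le j\le k. $$

Second, we use the operator $H^k$, the vector $c$ from Claim~\ref{claim11}(3) and the index $i=0$. Let $J_n:Y_k\to E_{k,0}$ be the embedding onto the $n$-th coordinate. Given a norm-one vector $y\in\bigcup_nF_{k,n}$, we take for $g_n$ the sequence with $y$ in the $n$-th place and zeros elsewhere, for all $n$ such that $y\in F_{k,n}$. Then $\omega_0(g_n)=J_ny$, and we obtain
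\begin{align*}
\frac12\limsup_{n\to\infty}\big\Vert(H^k)_{k,0}J_ny\big\Vert_0
&\le\lambda^{-k}K\tau^k+k\,\delta_k^{1-k}(Lk\delta_k)^k\\
&=K\Big(\frac\tau\lambda\Big)^k+k\Big(\frac Lk\Big)^k.
\end{align*}
We fix $k$ so large that the last expression is at most $1/4$.

Let $\varrho_n:E_{k,0}\to Y_k$ be the $n$-th coordinate map, and let $S_n=\varrho_n(H^k)_{k,0}J_n$. Since $Y_k$ is reflexive, the bounded sequence $(S_n)$ has a cluster point $S$ in the weak operator topology. The estimate above gives $\Vert Sy\Vert\le\frac12\Vert y\Vert$ on a dense subspace of $Y_k$. Hence $I-S$ is invertible.

On the other hand, $I-S_n=\varrho_n(I-H^k)_{k,0}J_n$. So all the operators $I-S_n$ lie in the weak operator closure of one bounded set of finite-rank operators on $Y_k$, and the same is true of $I-S$. It follows that the identity $(I-S)^{-1}(I-S)$ of $Y_k$ is boundedly approximable. This contradicts the choice of $Y_k$.
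\end{proof}

This completes the proof of Lemma~\ref{lemma1}.

\section{Second lemma}\label{sec:second}

\begin{lemma}\label{lemma2}
Let $\lambda>1$, and let $W$ and $M$ be as in Lemma~\ref{lemma1}. Then there exist a separable Banach space $Z$ with property $(L_2)$ and a closed subspace $X\subset W\oplus Z$ such that

{\rm (I)} $M\oplus\{0\}\subset X$, and $(W\oplus Z)/X$ is isomorphic to $W/M$,

{\rm (II)} the inclusion of $X$ extends to an isomorphism $\kappa$ of $X^{**}$ onto $W\oplus Z$ whose first coordinate is $w^*$-to-weak continuous,

{\rm (III)} $X$ has the $\pi_\lambda$-property in an equivalent norm.
\end{lemma}

Let $Q:W\to V=W/M$ be the quotient map, and let $V_n=QD_n$. We define $Z$ as the Banach space of all sequences $z=(z(n))_{n=1}^\infty$ with $z(n)\in V_n$ for which
$$ \Vert z\Vert=\sup\bigg(\sum_{s=1}^r\Big\Vert\sum_{n\in I_s}z(n)\Big\Vert^2\bigg)^{1/2}<\infty. $$
Here the supremum runs over all finite families $I_1,\dots,I_r$ of pairwise disjoint finite intervals of $\mathbb N$. We write $z|_n$ for $(z(1),\dots,z(n),0,0,\dots)$, with $z|_0=0$. For $v\in V_n$, we write $\iota_nv$ for the sequence with $v$ in the $n$-th place and zeros elsewhere. Clearly, $\Vert\iota_nv\Vert=\Vert v\Vert$, and $\Vert z|_n\Vert$ increases to $\Vert z\Vert$.

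\begin{claim}\label{claim21}
{\rm (1)} We have $z|_n\to z$ for every $z\in Z$. The formula $\sigma z=\sum_nz(n)$ defines an operator $\sigma:Z\to V$ with $\Vert\sigma\Vert\le1$.

{\rm (2)} The space $Z$ is separable and has $(L_2)$.

{\rm (3)} If $z_1,\dots,z_m$ are supported by successive finite intervals and $\sigma z_l=0$ for all $l$, then $\Vert\sum_lz_l\Vert^2\le2\sum_l\Vert z_l\Vert^2$.
\end{claim}

\begin{proof}
If the support of $z$ precedes the support of $z'$, then, joining families of intervals, we get
\begin{equation}\label{super}
\Vert z+z'\Vert^2\ge\Vert z\Vert^2+\Vert z'\Vert^2.
\end{equation}
So $\Vert z-z|_n\Vert^2\le\Vert z\Vert^2-\Vert z|_n\Vert^2\to0$, which gives (1) and the separability. Property $(L_2)$ follows from \eqref{super} by the gliding hump argument.

In (3), for any interval $I$, at most two of the vectors $\sum_{n\in I}z_l(n)$, $1\le l\le m$, are non-zero. Hence
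$$ \Big\Vert\sum_{n\in I}\sum_lz_l(n)\Big\Vert^2\le2\sum_l\Big\Vert\sum_{n\in I}z_l(n)\Big\Vert^2, $$
and it remains to sum over a family of disjoint intervals.
\end{proof}

We equip $W\oplus Z$ with the norm $\Vert w\Vert+\Vert z\Vert$ and define
$$ X=\big\{(w,z)\in W\oplus Z:Qw=\sigma z\big\}. $$
This is the kernel of the operator $(w,z)\mapsto Qw-\sigma z$, which maps $W\oplus Z$ onto $V$. So (I) holds. For $d\in D_n$ and $z\in Z$, we put
$$ [d,z]_n=\Big(d,\ z|_{n-1}+\iota_n\big(Qd-\sigma(z|_{n-1})\big)\Big). $$
This vector belongs to $X$, it depends linearly on $(d,z)$, and
\begin{equation}\label{bracket}
\big\Vert[d,z]_n\big\Vert\le2\Vert d\Vert+2\Vert z\Vert.
\end{equation}

\begin{claim}\label{claim22}
Property {\rm (II)} holds.
\end{claim}

\begin{proof}
The coordinate operators $(w,z)\mapsto w$ and $(w,z)\mapsto z(n)$ map $X$ into reflexive spaces. Their second adjoints assign to every $x^{**}\in X^{**}$ a vector $w\in W$ and a sequence $z$ with $z(n)\in V_n$, and we put $\kappa x^{**}=(w,z)$. Goldstine's theorem and the lower semicontinuity of the norms give $\Vert w\Vert+\Vert z\Vert\le\Vert x^{**}\Vert$. Thus $\kappa$ is an operator into $W\oplus Z$ which extends the inclusion and has the required continuity. We need to show that it is bijective.

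Given $(w,z)\in W\oplus Z$, choose $d_n\in D_n$ with $d_n\to w$. The sequence $[d_n,z]_n$ is bounded by \eqref{bracket}, and $\kappa$ maps each of its $w^*$-cluster points to $(w,z)$.

Assume that $\kappa x^{**}=0$ and $x^{**}(f)>1$ for some $f\in X^*$. Then $x^{**}$ lies in the $w^*$-closure of the convex set
$$ C=\{x\in X:\Vert x\Vert\le\Vert x^{**}\Vert,\ f(x)>1\}. $$
For every $l$, the image of $C$ under $(w,z)\mapsto(w,z|_l)$ has $0$ in its weak closure, and so in its norm closure. Hence there are $(w_l,z_l)\in C$ such that $w_l\to0$ in norm and $z_l\to0$ coordinatewise. Note that $\sigma z_l=Qw_l\to0$.

After passing to a subsequence, there are vectors $z_l'$ supported by successive finite intervals with $\Vert z_l-z_l'\Vert\to0$. Subtracting the small vector $\sigma z_l'$ in the last place of the corresponding interval, we can arrange that $\sigma z_l'=0$. Then $(0,z_l')\in X$, and $f(0,z_l')>1/2$ for all large $l$. But $\Vert z_1'+\dots+z_m'\Vert=O(\sqrt m)$ by Claim~\ref{claim21}(3), a contradiction.
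\end{proof}

By (i), the operator $I-\Phi$ vanishes on $M$. So there is an operator $\Psi:V\to W$ with
$$ \Psi Q=I-\Phi. $$
For $z\in Z$, we have $\sigma(z|_n)=Qd$ for some $d\in D_n$, and then $P_n\Psi\sigma(z|_n)=d-\Phi P_nd\in D_n$ by (ii) and (iii). Also $P_n\Phi W\subset D_n$. Hence we can define operators $T_n:X\to X$ by
$$ T_n(w,z)=\Big[P_n\big(\Phi w+\Psi\sigma(z|_n)\big),\ z\Big]_n. $$

\begin{claim}\label{claim23}
The operators $T_n$ are finite-rank projections which converge pointwise to the identity, and $T_mT_n=T_n$ for $m\ge n$.
\end{claim}

\begin{proof}
The spaces $X_n=\{(d,z)\in X:d\in D_n,\ z=z|_n\}$ are finite-dimensional and increasing, and $T_nX\subset X_n$. If $(d,z)\in X_n$, then $\sigma(z|_n)=Qd$, and so
$$ T_n(d,z)=[P_nd,z]_n=[d,z]_n=(d,z). $$
Thus $T_n$ is a projection onto $X_n$, and $T_mT_n=T_n$ for $m\ge n$.

The projections $P_n$ converge pointwise to the identity of $W$, as $\Vert P_n\Vert\le1$ and $P_n$ fixes $D_n$. Therefore, for $(w,z)\in X$, the vectors $d_n=P_n(\Phi w+\Psi\sigma(z|_n))$ converge to $\Phi w+\Psi Qw=w$. It follows that $Qd_n-\sigma(z|_{n-1})\to0$, and so $T_n(w,z)\to(w,z)$.
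\end{proof}

\begin{claim}\label{claim24}
There is a constant $C$ such that $\Vert T_{n_1}\cdots T_{n_m}\Vert\le C\lambda^m$ for all $m$ and all $n_1,\dots,n_m$.
\end{claim}

\begin{proof}
By Claim~\ref{claim23}, a factor $T_{n_i}$ with $n_i\ge n_{i+1}$ can be omitted. So we may assume that $n_1<\dots<n_m$. We show by induction on $m$ that
\begin{equation}\label{product}
T_{n_1}\cdots T_{n_m}(w,z)=\bigg[P_{n_1}\Big(\Phi^mw+\sum_{i=1}^m\Phi^{i-1}\Psi\sigma(z|_{n_i})\Big),\ z\bigg]_{n_1}.
\end{equation}
For $m=1$, this is the definition. For $m\ge2$, the induction hypothesis gives $T_{n_2}\cdots T_{n_m}(w,z)=[d,z]_{n_2}$, where
$$ d=P_{n_2}\Big(\Phi^{m-1}w+\sum_{i=2}^m\Phi^{i-2}\Psi\sigma(z|_{n_i})\Big). $$
The second component of $[d,z]_{n_2}$ agrees with $z$ in the first $n_1$ places. So $T_{n_1}$ maps this vector to $[P_{n_1}(\Phi d+\Psi\sigma(z|_{n_1})),z]_{n_1}$, and \eqref{product} follows from (ii).

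By (i), the first entry of the bracket in \eqref{product} has norm at most
$$ \lambda^m\Vert w\Vert+\frac{\lambda^m}{\lambda-1}\Vert\Psi\Vert\Vert z\Vert. $$
It remains to apply \eqref{bracket}.
\end{proof}

Finally, we put
$$ \Vert x\Vert'=\sup\big\{\lambda^{-m}\Vert T_{n_1}\cdots T_{n_m}x\Vert:m\ge0,\ n_1,\dots,n_m\in\mathbb N\big\},\quad x\in X, $$
where the empty product is the identity. This is an equivalent norm by Claim~\ref{claim24}, and $\Vert T_nx\Vert'\le\lambda\Vert x\Vert'$ by the definition. Together with Claim~\ref{claim23}, this gives (III) and proves Lemma~\ref{lemma2}.

\section{Proof of main results}

Fix $\lambda>1$. Let $W$ and $M$ be given by Lemma~\ref{lemma1}, and let $Z$, $X$ and $\kappa$ be given by Lemma~\ref{lemma2}. We equip $X$ with the norm from (III). By (I) and (II), the space $X^{**}$ is separable and $X^{**}/X$ is isomorphic to the reflexive space $W/M$. Part (a) of Theorem~\ref{thmmain} is (III).

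Let $(S_n)$ be an arbitrary approximating sequence on $X$. It is bounded by the uniform boundedness principle. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and define an operator $R$ on $X^{**}$ by
$$ Rx^{**}=w^*\text{-}\lim_{n\to\mathcal U}S_n^{**}x^{**}. $$

\begin{claim}\label{claim31}
For $1\le\mu<\lambda$, we have $\sup_m\mu^{-m}\Vert R^m\Vert=\infty$.
\end{claim}

\begin{proof}
Let $A$ be the compression to $W$ of the operator $\kappa R\kappa^{-1}$ on $W\oplus Z$. By the continuity stated in (II), it is the limit along $\mathcal U$, in the weak operator topology, of the compressions of the finite-rank operators $\kappa S_n^{**}\kappa^{-1}$. So $A$ is boundedly approximable. Since $R$ fixes the points of $X$, property (I) shows that $A$ fixes the points of $M$.

By (iv), every operator from $W$ into $Z$ is compact. Hence the compression to $W$ is multiplicative modulo compact operators. In particular, $A^m$ differs from the compression of $\kappa R^m\kappa^{-1}$ by a compact operator, and so
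$$ \Vert A^m\Vert_e\le\Vert\kappa\Vert\,\Vert\kappa^{-1}\Vert\,\Vert R^m\Vert. $$
The claim now follows from (v).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
It remains to verify (b) and (c). Suppose that an approximating sequence $(S_n)$ is bounded by some $\mu\in[1,\lambda)$ with respect to an equivalent norm on $X$. Then $R$ has norm at most $\mu$ with respect to the corresponding equivalent norm on $X^{**}$. So the sequence $\mu^{-m}\Vert R^m\Vert$ is bounded, contrary to Claim~\ref{claim31}. This proves (b).

Suppose that the members of an approximating sequence $(S_n)$ commute. For a fixed $n$, we have
$$ \Vert S_nS_m-S_n\Vert=\Vert S_mS_n-S_n\Vert\to0,\quad m\to\infty, $$
because $S_n$ has finite rank. As $S_n^{**}$ is $w^*$-continuous, it follows that $S_n^{**}R=S_n^{**}$. Taking the limit along $\mathcal U$, we get $R^2=R$. This contradicts Claim~\ref{claim31} with $\mu=1$, and (c) is proved.
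\end{proof}

Corollary~\ref{cor1} is the case $\lambda=1+\varepsilon$, since the projections associated with an FDD commute.

\begin{proof}[Proof of Corollary~\ref{cor2}]
A $C$-complemented subspace of a space with the $\mu$-BAP has the $C\mu$-BAP. So, if $U$ has the $\mu$-BAP, then (2) follows from Theorem~\ref{thmmain} with $\lambda>C\mu$. A space with a monotone basis has the MAP, and thus no space $X$ from Theorem~\ref{thmmain} is isomorphic to a $1$-complemented subspace of it. At the same time, every separable space with the BAP is isomorphic to a complemented subspace of a space with a basis \cite{jrz,pelczynski}. This gives (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bellenot} S.~F.~Bellenot, \emph{The $J$-sum of Banach spaces}, J. Funct. Anal. \textbf{48} (1982), 95--106.

\bibitem{cabcas} F.~Cabello S\'anchez and J.~M.~F.~Castillo, \emph{Duality and twisted sums of Banach spaces}, J. Funct. Anal. \textbf{175} (2000), 1--16.

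\bibitem{casazza} P.~G.~Casazza, \emph{Approximation properties}, Handbook of the geometry of Banach spaces, Vol.~I, North-Holland, 2001, 271--316.

\bibitem{caskal} P.~G.~Casazza and N.~J.~Kalton, \emph{Notes on approximation properties in separable Banach spaces}, Geometry of Banach spaces (Strobl, 1989), London Math. Soc. Lecture Note Ser. 158, Cambridge Univ. Press, 1990, 49--63.

\bibitem{davie} A.~M.~Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{enflo} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{figjoh} T.~Figiel and W.~B.~Johnson, \emph{The approximation property does not imply the bounded approximation property}, Proc. Amer. Math. Soc. \textbf{41} (1973), 197--200.

\bibitem{godkal} G.~Godefroy and N.~J.~Kalton, \emph{Approximating sequences and bidual projections}, Quart. J. Math. Oxford \textbf{48} (1997), 179--202.

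\bibitem{james} R.~C.~James, \emph{Separable conjugate spaces}, Pacific J. Math. \textbf{10} (1960), 563--571.

\bibitem{johnson1} W.~B.~Johnson, \emph{Finite-dimensional Schauder decompositions in $\pi_\lambda$ and dual $\pi_\lambda$ spaces}, Illinois J. Math. \textbf{14} (1970), 642--647.

\bibitem{johnson2} W.~B.~Johnson, \emph{A complementably universal conjugate Banach space and its relation to the approximation problem}, Israel J. Math. \textbf{13} (1972), 301--310.

\bibitem{jrz} W.~B.~Johnson, H.~P.~Rosenthal and M.~Zippin, \emph{On bases, finite dimensional decompositions and weaker structures in Banach spaces}, Israel J. Math. \textbf{9} (1971), 488--506.

\bibitem{kadec} M.~I.~Kadec, \emph{On complementably universal Banach spaces}, Studia Math. \textbf{40} (1971), 85--89.

\bibitem{kalost} N.~J.~Kalton and M.~I.~Ostrovskii, \emph{Distances between Banach spaces}, Forum Math. \textbf{11} (1999), 17--48.

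\bibitem{kurka1} O.~Kurka, \emph{Amalgamations of classes of Banach spaces with a monotone basis}, arXiv:1504.06862.

\bibitem{kurka} O.~Kurka, \emph{Non-universal families of separable Banach spaces}, arXiv:1508.05059.

\bibitem{lindenstrauss} J.~Lindenstrauss, \emph{On James's paper ``Separable conjugate spaces''}, Israel J. Math. \textbf{9} (1971), 279--284.

\bibitem{lintza} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces I}, Springer, 1977.

\bibitem{ma} Ma Yicen, \emph{The approximation property without the bounded approximation property in a separable Banach space and its dual}, arXiv:2611.07930.

\bibitem{pelczynski} A.~Pe\l czy\'nski, \emph{Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis}, Studia Math. \textbf{40} (1971), 239--243.

\bibitem{szarek} S.~J.~Szarek, \emph{A Banach space without a basis which has the bounded approximation property}, Acta Math. \textbf{159} (1987), 81--98.

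\end{thebibliography}

\end{document}
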